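\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{df}{Definition}[section]
\newtheorem{lm}[df]{Lemma}
\newtheorem{pr}[df]{Proposition}
\newtheorem{Th}[df]{Theorem}
\newtheorem{co}[df]{Corollary}
\newtheorem{rem}[df]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\av}{\operatorname{av}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}

\title{Surfaces with a $C^2$ metric and no $C^{1,1}$ isometric immersion in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the embedding problems of Nash and of Weyl have a negative answer for $C^2$ metrics on surfaces. In every smooth conformal class on a closed surface, a generic $C^2$ metric has no open subset with a $C^{1,1}$ isometric immersion into a Euclidean space of any dimension, or into a Hilbert space. The second derivatives of such a metric may have modulus of continuity $|\log t|^{-\gamma}$ for any $\gamma<1/6$, and on the sphere its curvature may be arbitrarily close to $1$. This also answers a question of Kapovitch and Lytchak on manifolds with two-sided curvature bounds.
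\end{abstract}

\section*{Introduction}

A closed manifold with a Riemannian metric of class $C^r$ has an isometric embedding of class $C^r$ into some Euclidean space when $r=1$ or $r\geqslant 3$ is an integer (Nash, \cite{Na1,Na2}), and when $r>2$ is not an integer (Jacobowitz, \cite{Ja}). For $0<r\leqslant 2$, K\"all\'en \cite{Ka} obtained embeddings of class $C^{r'}$ for all $r'<1+r/2$. Thus a $C^r$ metric has a $C^r$ isometric embedding for every real $r\geqslant 1$, with the possible exception of $r=2$. This is the regularity at which the curvature and the second fundamental form are first classically defined, and the question has remained open there (see the surveys \cite{Gr,DL}).

For surfaces, obstructions are known in codimension one. Pogorelov \cite{Po} found a $C^{2,1}$ metric with no local $C^2$ isometric immersion into $\R^3$, and Luo and Wang \cite{LW} recently found a smooth one. By the theorems above, these metrics do embed once the codimension is increased. In another direction, Cheng \cite{Ch} constructed smooth manifolds of bounded curvature with no Euclidean isometric immersion of bounded mean curvature. The control in that statement is on the curvature, and not on the second derivatives of the metric.

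We answer the $C^2$ question in the smallest possible dimension. Let $\Sigma$ be a closed smooth surface. For $0\leqslant\gamma<1$, let $X_\gamma$ be the completion of $C^\infty(\Sigma)$ for the norm
$$\|\psi\|_\gamma=\|\psi\|_{C^2}+\sup_{0<|x-y|\leqslant 1/2}\big|\log|x-y|\big|^{\gamma}\,\|D^2\psi(x)-D^2\psi(y)\|,$$
computed in a fixed finite family of closed coordinate discs whose interiors cover $\Sigma$. In particular $X_0=C^2(\Sigma)$. A $C^1$ map $u$ with values in a real Hilbert space is an isometric immersion of $g$ if $\ps{\partial_iu}{\partial_ju}=g_{ij}$. It is $C^{1,1}$ if its differential is locally Lipschitz.

\begin{Th}\label{main}
Let $g_0$ be a smooth metric on $\Sigma$ and let $0\leqslant\gamma<1/6$. For all $\psi$ in a dense $G_\delta$ subset of $X_\gamma$, no nonempty open subset of $(\Sigma,e^{2\psi}g_0)$ has a $C^{1,1}$ isometric immersion into a Hilbert space. In particular, none has a $C^2$ isometric immersion into any $\R^N$.

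The same conclusion holds for a dense $G_\delta$ subset of the space of all $C^2$ metrics on $\Sigma$.
\end{Th}

Higher dimensions follow by restriction to a surface (remark \ref{higher}).

By the Gauss equation, the problem reduces to the Monge--Amp\`ere system (see \cite{Le})
\begin{equation}\label{MA}
\ps{u_{11}}{u_{22}}-|u_{12}|^2=\kappa+\Delta f,
\end{equation}
where $\kappa$ is a constant, $f$ is bounded in $C^2$ and $u$ is vector valued. We follow the general scheme of Burago--Kleiner \cite{BK} and McMullen \cite{Mc} for the prescribed Jacobian equation: data which oscillate on many nested scales force a bounded quantity to grow. Tak\'a\v{c} \cite{Ta} extended that scheme to infinite sums of Jacobians. These results do not apply to \eqref{MA}, because
$$\Delta f=\det D^2\big(f+\tfrac12|x|^2\big)-\det D^2f-1$$
\emph{is} a sum of Jacobians of $C^1$ maps. The same formula solves \eqref{MA} when the target has an indefinite scalar product. An obstruction must therefore use positive definiteness, and it must keep the whole Hessian of $f$ bounded.

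We build $f$ by superposing plane waves, as in the laminate constructions of \cite{CFM} (see also \cite{KK}), and we follow the quantity $|u_{11}|^2-2f_{11}$. A wave in the direction $(1,0)$ increases it by a definite amount. The new point is the identity \eqref{identity}. It shows that a wave in the direction $(\beta,1)$, which changes $f_{11}$ by $\pm\beta^2$, decreases this quantity by at most $O(|\beta|^3)$. About $\beta^{-2}$ such waves bring $D^2f$ back to its initial value with a total loss of $O(|\beta|)$, and the process can then be repeated.

The plan is the following:
\begin{itemize}
\item section \ref{known} fixes the notation and recalls some classical identities,
\item section \ref{waves} describes one wave, and section \ref{estimates} estimates its effect on $|u_{11}|^2$,
\item section \ref{system} contains a quantitative non-solvability theorem for \eqref{MA},
\item theorem \ref{main} is deduced in section \ref{generic}, and section \ref{applications} gives applications to the Weyl problem and to surfaces of bounded curvature.
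\end{itemize}

\section{Known results}\label{known}

The letter $H$ denotes a real Hilbert space. Our maps have separable range, so $H$ may be assumed separable. Lipschitz maps from an open subset of $\R^2$ to $H$ are differentiable almost everywhere, and their derivatives are also their weak derivatives. Subscripts on a map denote partial derivatives. For a symmetric $2\times2$ matrix $U$ with entries in $H$, we set
$$\|U\|=\max_{i,j}|U_{ij}|,\qquad \det U=\ps{U_{11}}{U_{22}}-|U_{12}|^2 .$$
Squares are closed, with sides parallel to the axes, and $\av_Q$ is the mean value over a square $Q$. Unless otherwise stated, the constants $C$, and those implied by $O(\cdot)$, are absolute. They never depend on $H$.

We start with the Gauss equation in coordinates. For a metric $g$ on an open subset of $\R^2$, let
$$\LL g=\partial_1\partial_2g_{12}-\tfrac12\partial_2^2g_{11}-\tfrac12\partial_1^2g_{22}.$$

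\begin{lm}\label{gauss}
If $u$ is a $C^{1,1}$ isometric immersion of a $C^2$ metric $g$ into $H$, then $\det D^2u=\LL g$ almost everywhere.
\end{lm}
\begin{proof}
The identity $\det D^2u=\partial_2\ps{u_{11}}{u_2}-\partial_1\ps{u_{12}}{u_2}$ holds for smooth maps. By mollification it holds for $C^{1,1}$ maps in the sense of distributions. It remains to substitute $\ps{u_{11}}{u_2}=\partial_1g_{12}-\frac12\partial_2g_{11}$ and $\ps{u_{12}}{u_2}=\frac12\partial_1g_{22}$.
\end{proof}

The next lemma expresses that the determinant is a null Lagrangian.

\begin{lm}\label{null}
Let $Q$ be a square of side $r$ and let $a,b:Q\to H$ be smooth, with $\|D^2a\|\leqslant M$ and $\|D^2b\|\leqslant M$. Then
$$\big|\av_Q\det D^2a-\av_Q\det D^2b\big|\leqslant \frac{CM}{r}\,\sup_Q|\nabla a-\nabla b| .$$
\end{lm}
\begin{proof}
With $d=a-b$, we have
$$\det D^2a-\det D^2b=\partial_1\big(\ps{d_1}{a_{22}}-\ps{d_2}{b_{12}}\big)+\partial_2\big(\ps{d_2}{b_{11}}-\ps{d_1}{a_{12}}\big),$$
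and we apply the divergence theorem.
\end{proof}

Finally, for $s>0$, let $F^s(x)$ be the mean value of a map $F$ over the square $x+[-s/2,s/2]^2$. These averaging operators commute with each other and with derivatives. They satisfy
\begin{equation}\label{box}
|F^s|\leqslant\sup|F|,\qquad \Lip F^s\leqslant \frac Cs\sup|F|,\qquad |F^s-F|\leqslant s\Lip F .
\end{equation}
We will also use that, for a square $Q$ of side $r$, a bounded function $h$ and $z\in\R^2$,
\begin{equation}\label{shift}
\big|\av_Qh(\cdot+z)-\av_Qh\big|\leqslant \frac{C|z|}{r}\sup|h| .
\end{equation}

\section{A wave on a square}\label{waves}

Let $\lambda>0$ be smaller than a suitable absolute constant, with $1/\lambda$ an integer. To a square $Q$ of side $r$ we associate the lengths
$$s=\lambda r,\qquad t=\lambda^2r,\qquad p=\lambda^3r,\qquad r'=\lambda^4r .$$
Let $\xi$ be either $(1,0)$ or $(\beta,1)$ with $|\beta|\leqslant1$, and let $\eta=(\xi_2,-\xi_1)$. Let $\chi$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$. We set
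$$\zeta(x)=\chi(\xi\cdot x/p).$$
One of the coordinates of $\xi$ is $1$, so $\zeta$ has mean zero on every square whose side is an integer multiple of $p$.

\begin{lm}\label{wave}
Divide $Q$ into a grid of squares of side $r'$. There are a smooth function $\varphi_{Q,\xi}$, compactly supported in the interior of $Q$, and a family of squares of the grid, called the children of $Q$, such that:
\begin{enumerate}
\item[(i)] $\|D^2\varphi_{Q,\xi}\|\leqslant C$ and $\|D^3\varphi_{Q,\xi}\|\leqslant C/r'$;
\item[(ii)] on each child, $\zeta$ has a constant value $\sigma=\pm1$, called the sign of the child, and $D^2\varphi_{Q,\xi}=\sigma\,\xi\otimes\xi$;
\item[(iii)] for $\sigma=\pm1$, the set $\mathcal C^\sigma$ of children of sign $\sigma$ is nonempty, and every bounded measurable function $h$ satisfies
\begin{equation}\label{children}
\frac1{\#\mathcal C^\sigma}\sum_{Q'\in\mathcal C^\sigma}\av_{Q'}h=\av_Q\big((1+\sigma\zeta)h\big)+O(\lambda\sup|h|).
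\end{equation}
\end{enumerate}
\end{lm}
\begin{proof}
Mollify $\chi$ with a smooth probability kernel supported in $[-\lambda,\lambda]$. The result has mean zero, so it is the second derivative of a smooth $1$-periodic function $\rho$. We can arrange that $|\rho|,|\rho'|,|\rho''|\leqslant1$ and $|\rho'''|\leqslant C/\lambda$. Let $\theta$ be a smooth function, compactly supported in the interior of $Q$, equal to $1$ at distance at least $s$ from $\partial Q$, with $\|D^k\theta\|\leqslant Cs^{-k}$ for $k\leqslant3$. We set
$$\varphi_{Q,\xi}(x)=\theta(x)\,p^2\rho(\xi\cdot x/p).$$
Point (i) follows from $p\leqslant s$ and $r'=\lambda p$.

The children are the squares of the grid which are at distance more than $s$ from $\partial Q$ and on which $\xi\cdot x/p$ stays at distance more than $\lambda$ from $\frac12\mathbb Z$. This gives (ii).

On a square of the grid, $\xi\cdot x/p$ varies by at most $2\lambda$. Hence the squares which are not children have total area $O(\lambda r^2)$. The children of sign $\sigma$ therefore cover the set $Q\cap\{\zeta=\sigma\}$, whose area is $r^2/2$, up to a set of area $O(\lambda r^2)$. This gives (iii).
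\end{proof}

A derivative taken along the stripes is almost uncorrelated with them. This is an elementary case of compensated compactness (\cite{Mu}), which we need with a rate.

\begin{lm}\label{stripes}
Let $\Phi:Q\to H$ be smooth with $|\nabla\Phi|\leqslant M$. Let $G:Q\to H$ satisfy $|G|\leqslant M$ and $\Lip G\leqslant M/s$, and let $h:Q\to\R$ satisfy $\Lip h\leqslant M^2/s$. Then
$$\av_Q\big(\zeta\,\ps{\partial_\eta\Phi}{G}\big)=O(M^2\lambda),\qquad \av_Q(\zeta h)=O(M^2\lambda).$$
\end{lm}
\begin{proof}
Divide $Q$ into squares $T$ of side $t$. On each of them, replacing $G$ and $h$ by their values at the center $x_T$ causes an error $O(M^2t/s)=O(M^2\lambda)$. Since $\av_T\zeta=0$, the second estimate follows.

For the first one, let $b=\ps{\Phi}{G(x_T)}$, so that $|\nabla b|\leqslant M^2$. Let $\Psi$ be a periodic primitive of $\chi$ with $|\Psi|\leqslant 1$, and let $\psi(x)=p\,\Psi(\xi\cdot x/p)$. Then $\nabla\psi=\zeta\xi$, and
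$$\zeta\,\partial_\eta b=\psi_2b_1-\psi_1b_2=\partial_2(\psi b_1)-\partial_1(\psi b_2).$$
The divergence theorem gives $\av_T(\zeta\,\partial_\eta b)=O(M^2p/t)=O(M^2\lambda)$.
\end{proof}

\section{The effect of a wave on the energy}\label{estimates}

In this section $M\geqslant2$, and $u$ is a smooth map from a neighborhood of $[-\frac12,\frac32]^2$ to $H$ with $\|D^2u\|\leqslant M$. We assume that $M^2\lambda$ is smaller than a suitable absolute constant.

\begin{df}\rm
For a square $Q\subset[0,1]^2$ of side $r$, we set
$$E(Q)=\av_Q\big|(u^{\lambda r})_{11}\big|^2,\qquad J(Q)=\av_Q\det D^2u .$$
We call $E(Q)$ the energy of $Q$. It lies in $[0,M^2]$.
\end{df}

By lemma \ref{null} and \eqref{box}, every such square satisfies
\begin{equation}\label{J}
\av_Q\det D^2u^{\lambda r}=J(Q)+O(M^2\lambda).
\end{equation}
We now fix $Q$ and $\xi$ as in section \ref{waves}, and we assume that
\begin{equation}\label{hyp}
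\big|J(Q')-J(Q)-\sigma|\xi|^2\big|\leqslant4\lambda\qquad\text{for all }\sigma=\pm1\text{ and }Q'\in\mathcal C^\sigma .
\end{equation}
Let $v=u^{\lambda r'}$, so that $E(Q')=\av_{Q'}|v_{11}|^2$ for every child $Q'$. Since $v^s=(u^s)^{\lambda r'}$, the bounds \eqref{box} give
\begin{equation}\label{uv}
\|D^2v\|\leqslant M,\qquad \|D^2v^s-D^2u^s\|\leqslant CM\lambda .
\end{equation}

The first estimate concerns waves whose direction is close to $(0,1)$.

\begin{pr}\label{slanted}
Assume that $\xi=(\beta,1)$ and that \eqref{hyp} holds. For each $\sigma=\pm1$, there is a child $Q'$ of sign $\sigma$ such that
$$E(Q')\geqslant E(Q)+2\sigma\beta^2-CM^2\big(|\beta|^3+\lambda\big).$$
\end{pr}
\begin{proof}
Consider the nonnegative quadratic form
$$q(U)=|U_{11}-\beta^2U_{22}|^2+2\beta^2|U_{12}-\beta U_{22}|^2 .$$
Expanding the squares, we find
\begin{equation}\label{identity}
q(U)=|U_{11}|^2-2\beta^2\det U-4\beta^3\ps{U_{12}}{U_{22}}+3\beta^4|U_{22}|^2 .
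\end{equation}
On the other hand, $q$ involves only derivatives along the stripes. Indeed $\eta=(1,-\beta)$, so that $q(D^2v)=|F|^2$, where
$$F=\partial_\eta\Phi,\qquad \Phi=\big(v_1+\beta v_2,\ \sqrt2\,\beta v_2\big)\in H\oplus H .$$

Let $G=(F^s)^s$. Then $|G|\leqslant CM$ and $\Lip G\leqslant CM/s$. We have $1+\sigma\zeta\geqslant0$ and $|F|^2\geqslant2\ps FG-|G|^2$. Lemma \ref{stripes}, applied with $h=|G|^2$, therefore gives
$$\av_Q\big((1+\sigma\zeta)|F|^2\big)\geqslant\av_Q\big(2\ps FG-|G|^2\big)-CM^2\lambda .$$
By \eqref{shift} and the symmetry of the square $[-s/2,s/2]^2$,
$$\av_Q\ps FG=\av_Q|F^s|^2+O(M^2\lambda).$$
By Jensen's inequality and \eqref{shift},
$$\av_Q|G|^2\leqslant\av_Q|F^s|^2+CM^2\lambda .$$
Moreover $|F^s|^2=q(D^2v^s)=q(D^2u^s)+O(M^2\lambda)$ by \eqref{uv}. We conclude that
$$\av_Q\big((1+\sigma\zeta)\,q(D^2v)\big)\geqslant\av_Qq(D^2u^s)-CM^2\lambda .$$

By \eqref{children}, some child $Q'$ of sign $\sigma$ satisfies
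$$\av_{Q'}q(D^2v)\geqslant\av_Qq(D^2u^s)-CM^2\lambda .$$
We apply \eqref{identity} on both sides, and \eqref{J} to both $Q$ and $Q'$:
$$E(Q')-2\beta^2J(Q')\geqslant E(Q)-2\beta^2J(Q)-CM^2\big(|\beta|^3+\lambda\big).$$
Finally, \eqref{hyp} gives $2\beta^2\big(J(Q')-J(Q)\big)=2\sigma\beta^2+O(\beta^4+\lambda)$.
\end{proof}

A wave in the direction $(1,0)$ produces a strict gain.

\begin{pr}\label{gain}
Assume that $\xi=(1,0)$ and that \eqref{hyp} holds. There are a sign $\sigma$ and a child $Q'$ of sign $\sigma$ such that
$$E(Q')\geqslant E(Q)+2\sigma+\frac{c_0}{M^2}-CM^2\lambda,\qquad\text{where } c_0=\frac1{288}.$$
\end{pr}
\begin{proof}
Let $w=v-v^s$, $U=D^2v^s$ and $a=(\av_Q|w_{11}|^2)^{1/2}$.

\emph{We first bound $a$ from below.} We have $\|D^2w\|\leqslant2M$ and $|\nabla w|\leqslant CMs$. Lemma \ref{null}, applied to $w$ and $0$, gives $\av_Q\det D^2w=O(M^2\lambda)$. Hence
\begin{equation}\label{w12}
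\av_Q|w_{12}|^2\leqslant2Ma+CM^2\lambda .
\end{equation}
Now write
$$\det D^2v=\det U+\ps{U_{11}}{w_{22}}-2\ps{U_{12}}{w_{12}}+\ps{w_{11}}{v_{22}}-|w_{12}|^2,$$
multiply by $\zeta$ and average over $Q$. Here $\partial_\eta=-\partial_2$, $\|U\|\leqslant M$ and $\Lip U\leqslant CM/s$. By lemma \ref{stripes}, the first three terms contribute $O(M^2\lambda)$. With \eqref{w12}, we obtain
$$\av_Q\big(\zeta\det D^2v\big)\leqslant3Ma+CM^2\lambda .$$
The left-hand side can be computed. By \eqref{children}, \eqref{J} for the children, and \eqref{hyp},
$$\av_Q\big((1+\sigma\zeta)\det D^2v\big)=J(Q)+\sigma+O(M^2\lambda)\qquad(\sigma=\pm1).$$
Subtracting these two equalities gives $\av_Q(\zeta\det D^2v)=1+O(M^2\lambda)$. Since $M^2\lambda$ is small,
\begin{equation}\label{a}
a\geqslant\frac1{6M}.
\end{equation}

\emph{We now convert this into a gain of energy.} Let $F=v_{11}$, and let $z,z'$ be independent random points, uniformly distributed in $S=[-s/2,s/2]^2$. For each $x$,
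$$(|F|^2)^s(x)-|F^s(x)|^2=\tfrac12\,\mathbb E\,|F(x+z)-F(x+z')|^2 .$$
On $S$, the density of $z-z'$ is at least one quarter of the density of $z$. Averaging over $Q$, and using \eqref{shift} and then Jensen's inequality, we get
\begin{align*}
\av_Q|F|^2-\av_Q|F^s|^2&\geqslant\tfrac12\,\mathbb E\,\av_Q|F(\cdot+z-z')-F|^2-CM^2\lambda\\
&\geqslant\tfrac18\,\mathbb E\,\av_Q|F(\cdot+z)-F|^2-CM^2\lambda\\
&\geqslant\tfrac18\,a^2-CM^2\lambda .
\end{align*}
By \eqref{uv}, $\av_Q|F^s|^2=E(Q)+O(M^2\lambda)$. Let $E^\sigma$ be the mean energy of the children of sign $\sigma$. By \eqref{children}, $\frac12(E^++E^-)=\av_Q|F|^2+O(M^2\lambda)$. With \eqref{a}, this yields
$$\tfrac12\big((E^+-2)+(E^-+2)\big)\geqslant E(Q)+\frac{c_0}{M^2}-CM^2\lambda .$$
We choose the sign $\sigma$ for which $E^\sigma-2\sigma$ is larger, and then a child of that sign whose energy is at least $E^\sigma$.
\end{proof}

\section{Non-solvability of the Monge--Amp\`ere system}\label{system}

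\begin{Th}\label{model}
For every $M\geqslant2$ there are a number $\delta\in[M^{-C},1]$ and a smooth function $f$, compactly supported in $(0,1)^2$, with
$$\|f\|_{C^2}\leqslant C,\qquad \|f\|_{C^3}\leqslant\exp(CM^{12}\log M),$$
which have the following property. For every Hilbert space $H$ and every $\kappa\in\R$, there is no $C^{1,1}$ map $u:(-1,2)^2\to H$ such that $\|D^2u\|\leqslant M$ almost everywhere and
$$|\det D^2u-\kappa-\Delta f|\leqslant\delta\quad\text{almost everywhere on }[0,1]^2 .$$
\end{Th}

\begin{proof}
Let $A\geqslant 2$ be a large absolute constant, to be chosen below. We set
$$m=\lceil A^2M^8\rceil,\qquad\alpha=(2m)^{-1/2},\qquad\delta=\lambda=m^{-2},\qquad n=\lfloor2M^4/c_0\rfloor+1 .$$
For $A$ large, $M^2\lambda$ is as small as required in section \ref{estimates}.

\emph{Construction of $f$.} To \emph{split} a square $Q$ in the direction $\xi$ means to record the function $\varphi_{Q,\xi}$ of lemma \ref{wave} and to form the children of $Q$. To perform the \emph{move} $(\beta,\tau)$ on a family of squares, where $\tau=\pm1$, means to split each of them in the direction $(\beta,1)$ and to replace the family by all the children of sign $\tau$. The children of the other sign are never split.

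A \emph{cycle} started at a square $Q$ is the following procedure. First split $Q$ in the direction $(1,0)$. Then, for each $\sigma=\pm1$, take the family of children of sign $\sigma$ and perform on it, $m$ times in a row, the four moves
\begin{equation}\label{moves}
(\alpha,-\sigma),\qquad(-\alpha,-\sigma),\qquad(0,\sigma),\qquad(0,\sigma).
\end{equation}
The squares of the two resulting families are the \emph{final squares} of the cycle.

We start a cycle at $Q_0=[0,1]^2$, then a cycle at each of its final squares, and so on for $n$ rounds in all. This produces a finite tree of squares, of depth
$$N=n(4m+1)\leqslant CM^{12}.$$
Let $f$ be the sum of all the recorded functions. It depends only on $M$.

\emph{Bounds on $f$.} Attach a matrix $W_Q$ to each square of the tree: $W_{Q_0}=0$, and $W_{Q'}=W_Q+\tau\,\xi\otimes\xi$ if $Q'$ is a child of sign $\tau$ of a square $Q$ split in the direction $\xi$. By lemma \ref{wave}, the functions recorded at the strict ancestors of $Q$ have a sum whose Hessian on $Q$ is the constant $W_Q$.

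Let $e_1,e_2$ be the standard basis. Since
$$(\alpha,1)\otimes(\alpha,1)+(-\alpha,1)\otimes(-\alpha,1)-2\,e_2\otimes e_2=2\alpha^2\,e_1\otimes e_1=\frac1m\,e_1\otimes e_1,$$
the four moves \eqref{moves} add $-\frac\sigma m\,e_1\otimes e_1$ to the matrix. Their $m$ repetitions cancel the matrix $\sigma\,e_1\otimes e_1$ added at the start of the cycle. Hence $W_Q=0$ for all final squares, and $\|W_Q\|\leqslant5$ throughout the tree.

Given $x\in(0,1)^2$, let $Q$ be the smallest split square which contains $x$ in its interior, and let $\xi$ be its direction. Near $x$ we have $D^2f=W_Q+D^2\varphi_{Q,\xi}$. Therefore
$$\|D^2f\|\leqslant C,\qquad\|D^3f\|\leqslant C\lambda^{-4N}\leqslant\exp(CM^{12}\log M).$$
The derivatives of lower order are bounded because $f$ is supported in $Q_0$.

If $Q$ is any square of the tree, a recorded function which does not come from a strict ancestor of $Q$ either vanishes on $Q$ or is compactly supported in its interior. In both cases its Laplacian has mean zero on $Q$. Thus
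\begin{equation}\label{trace}
\av_Q\Delta f=\tr W_Q .
\end{equation}

\emph{Growth of the energy.} Suppose that a map $u$ as in the statement exists. By \eqref{trace}, we have $|J(Q)-\kappa-\tr W_Q|\leqslant\lambda$ for every square of the tree. Mollification preserves the bound $\|D^2u\|\leqslant M$, and the mollified Hessians converge almost everywhere. As the tree is finite, we may replace $u$ by a smooth map on a neighborhood of $[-\frac12,\frac32]^2$ such that $\|D^2u\|\leqslant M$ and
$$|J(Q)-\kappa-\tr W_Q|\leqslant2\lambda$$
for every square of the tree. Then \eqref{hyp} holds at every split square.

Consider a cycle started at $Q$. Proposition \ref{gain} selects a sign $\sigma$ and a child of that sign. Proposition \ref{slanted} then selects, at each of the $4m$ moves which follow, a child of the prescribed sign. Over these moves $(\beta,\tau)$, the terms $2\tau\beta^2$ add up to $-4\sigma m\alpha^2=-2\sigma$. This cancels the term $2\sigma$ in proposition \ref{gain}. We reach a final square $\widetilde Q$ with
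$$E(\widetilde Q)\geqslant E(Q)+\frac{c_0}{M^2}-C_1M^2\,m(\alpha^3+\lambda),$$
where the absolute constant $C_1$ does not depend on $A$. Now
$$m(\alpha^3+\lambda)=\frac\alpha2+\frac1m\leqslant2\alpha\leqslant\frac2{AM^4}.$$
Taking $A\geqslant4C_1/c_0$, we obtain
$$E(\widetilde Q)\geqslant E(Q)+\frac{c_0}{2M^2}.$$
After $n$ cycles we find a square whose energy is at least $nc_0/(2M^2)>M^2$. This is a contradiction.
\end{proof}

\section{Generic metrics}\label{generic}

Let $B$ be an open coordinate disc in $\Sigma$, relatively compact in the domain of its chart, and let $k\geqslant1$. We denote by $\EE(B,k)$ the set of $C^2$ metrics on $\Sigma$ whose restriction to $B$ has a $C^{1,1}$ isometric immersion $u$ into some Hilbert space, with $\|D^2u\|\leqslant k$ almost everywhere in the chart.

\begin{lm}\label{perturb}
Let $g$ be a smooth metric on $\Sigma$ and let $0\leqslant\gamma<1/6$. There are functions $\phi\in C_c^\infty(B)$, with $\|\phi\|_\gamma$ arbitrarily small, such that $e^{-2\phi}g$ is not in the $C^2$ closure of $\EE(B,k)$.
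\end{lm}
\begin{proof}
After an affine change of coordinates, and after increasing $k$ accordingly, we may assume that $0\in B$ and that $g(0)$ is the identity matrix. Let $M\geqslant\max(2,k)$, and let $f$ and $\delta$ be given by theorem \ref{model}. We set
$$\varepsilon=(k/M)^2,\qquad r=\varepsilon\delta/K,\qquad\phi(x)=\varepsilon r^2f(x/r).$$
Here $K$ is a large constant which depends only on $g$, $B$ and the chart. In particular we require that $[-r,2r]^2\subset B$.

We have $|\phi|\leqslant Cr^2$, $|\nabla\phi|\leqslant Cr$ and $\|D^2\phi\|\leqslant C$. The terms of $\LL(e^{-2\phi}g)$ which contain second derivatives of $\phi$ are
$$e^{-2\phi}\big(g_{22}\,\phi_{11}+g_{11}\,\phi_{22}-2g_{12}\,\phi_{12}\big).$$
As $g$ is smooth and $g(0)$ is the identity, we can choose $K$, independently of $M$, so that
$$\big|\LL(e^{-2\phi}g)-\LL g(0)-\Delta\phi\big|\leqslant\frac{Kr}2=\frac{\varepsilon\delta}2\qquad\text{on }[0,r]^2 .$$
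Every metric $g'$ in some $C^2$ neighborhood of $e^{-2\phi}g$ then satisfies
$$|\LL g'-\LL g(0)-\Delta\phi|\leqslant\varepsilon\delta\qquad\text{on }[0,r]^2 .$$

Suppose that such a metric $g'$ belongs to $\EE(B,k)$, with immersion $u$. The map $\tilde u(y)=\varepsilon^{-1/2}r^{-2}u(ry)$ is defined on $(-1,2)^2$, and $\|D^2\tilde u\|\leqslant M$. By lemma \ref{gauss},
$$\big|\det D^2\tilde u-\varepsilon^{-1}\LL g(0)-\Delta f\big|\leqslant\delta$$
almost everywhere on $[0,1]^2$. This contradicts theorem \ref{model}.

It remains to estimate $\phi$. Let $\Lambda=r^{-1}\exp(CM^{12}\log M)$. Then $\|\phi\|_{C^2}\leqslant C\varepsilon$ and
$$\|D^2\phi(x)-D^2\phi(y)\|\leqslant C\varepsilon\min\big(1,\Lambda|x-y|\big).$$
For $0<d\leqslant\frac12$ and $\Lambda\geqslant e$, we have $|\log d|^\gamma\min(1,\Lambda d)\leqslant(\log\Lambda)^\gamma$. Hence, with constants $K'$ and $K''$ independent of $M$,
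$$\|\phi\|_\gamma\leqslant K'\varepsilon(\log\Lambda)^\gamma\leqslant K''M^{12\gamma-2}(\log M)^\gamma .$$
Since $\gamma<1/6$, this tends to $0$ as $M\to\infty$.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Fix a countable base of the topology of $\Sigma$ made of discs $B$ as above. For such a disc and an integer $k\geqslant1$, let $\mathcal O(B,k)$ be the set of $\psi\in X_\gamma$ for which $e^{2\psi}g_0$ is not in the $C^2$ closure of $\EE(B,k)$. This set is open. It is dense, because smooth functions are dense in $X_\gamma$ and lemma \ref{perturb} applies to $g=e^{2\psi}g_0$ when $\psi$ is smooth. By Baire's theorem, the intersection of all the sets $\mathcal O(B,k)$ is a dense $G_\delta$.

If a nonempty open subset of $(\Sigma,e^{2\psi}g_0)$ has a $C^{1,1}$ isometric immersion $u$, then it contains the closure of a disc $B$ of the base, and $D^2u$ is bounded on $B$. Thus $e^{2\psi}g_0\in\EE(B,k)$ for some $k$, and $\psi$ is not in the intersection.

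The second statement is proved in the same way. Indeed, the $C^2$ metrics form an open subset of a Banach space, in which the smooth metrics are dense.
\end{proof}

\begin{rem}\label{higher}\rm
Theorem \ref{main} holds on closed manifolds of every dimension $d\geqslant2$. In lemma \ref{perturb}, write $x=(x',x'')\in\R^2\times\R^{d-2}$ and take
$$\phi(x)=\varepsilon r^2f(x'/r)\,\theta(x''/r),$$
where $\theta$ is a fixed smooth cut-off function with $\theta(0)=1$. The bounds on $\phi$ are unchanged, and the contradiction is obtained by restricting $u$ to the plane $x''=0$.

The target may also be any smooth Riemannian manifold, since we can compose with a smooth isometric embedding of that manifold.
\end{rem}

\begin{rem}\rm
By Jacobowitz's theorem, the modulus $|\log t|^{-\gamma}$ cannot be replaced by a positive power of $t$. We do not claim that the exponent $1/6$ is optimal.
\end{rem}

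\section{Applications: the Weyl problem and bounded curvature}\label{applications}

Weyl's problem asks for a $C^2$ isometric embedding into $\R^3$ of a sphere with positive curvature. It was solved by Nirenberg \cite{Ni} for $C^4$ metrics and by Heinz \cite{He} for $C^3$ metrics. For $C^2$ metrics it can have no solution, even locally and even if the codimension is left free.

\begin{co}\label{weyl}
For every $\varepsilon>0$ there is a $C^2$ metric on $S^2$, conformal to the round one and with Gauss curvature between $1-\varepsilon$ and $1+\varepsilon$, no nonempty open subset of which has a $C^{1,1}$ isometric immersion into a Hilbert space.
\end{co}
\begin{proof}
Apply theorem \ref{main} to the round metric $g_0$, and choose $\psi$ close to $0$ in $C^2$. The curvature of $e^{2\psi}g_0$ is $e^{-2\psi}(1-\Delta_{g_0}\psi)$.
\end{proof}

A $C^{1,1}$ submanifold of a Euclidean space has two-sided curvature bounds in the sense of Alexandrov. Kapovitch and Lytchak \cite[\S1.3]{KL} ask whether, conversely, every manifold with such bounds has a length-preserving embedding as a $C^{1,1}$ submanifold of a Euclidean space, at least locally.

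\begin{co}
The spheres of corollary \ref{weyl} have two-sided curvature bounds in the sense of Alexandrov. None of their nonempty open subsets has a length-preserving embedding as a $C^{1,1}$ submanifold of a Euclidean space.
\end{co}
\begin{proof}
A $C^2$ metric on a closed surface is a $C^2$ limit of smooth metrics. These have uniformly bounded curvature and injectivity radius uniformly bounded below, so the limit has two-sided curvature bounds (see \cite{BN}).

In a $C^{1,1}$ parametrization of a submanifold, the induced metric is locally Lipschitz. An isometry between two locally Lipschitz Riemannian metrics is of class $C^{1,1}$ (\cite{LY}, see also \cite{KL}). An embedding as in the statement would therefore be a $C^{1,1}$ isometric immersion, which corollary \ref{weyl} excludes.
\end{proof}

Finally, theorem \ref{model} has a consequence for smooth metrics. The phenomenon found in \cite{Ch} occurs arbitrarily close to the flat plane in the uniform $C^2$ norm, and it persists for infinite dimensional targets.

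\begin{co}
There are smooth conformal metrics on $\R^2$, arbitrarily close to the Euclidean metric in the uniform $C^2$ norm, which have no $C^2$ isometric immersion with bounded mean curvature into any Hilbert space.
\end{co}
\begin{proof}
For each integer $j\geqslant2$, let $f^{(j)}$ be the function given by theorem \ref{model} for $M=j$. For small $\varepsilon>0$, we set
$$F(x)=\sum_{j\geqslant2}f^{(j)}(x-4je_1),\qquad g=(1-2\varepsilon F)\,(dx_1^2+dx_2^2).$$
The supports of the terms are disjoint. So $g$ is smooth and within $C\varepsilon$ of the Euclidean metric in $C^2$, and $\LL g=\varepsilon\Delta F$. Its Christoffel symbols $\Gamma_{ab}^c$ and its curvature $K_g$ are bounded.

Let $u$ be a $C^2$ isometric immersion of $g$, with second fundamental form $\mathrm{II}$ and bounded mean curvature vector $\tr_g\mathrm{II}$. The Gauss equation, which holds for $u$ by lemma \ref{gauss}, reads $|\mathrm{II}|^2=|\tr_g\mathrm{II}|^2-2K_g$. Hence $\mathrm{II}$ is bounded, and so is $u_{ab}=\sum_c\Gamma_{ab}^cu_c+\mathrm{II}_{ab}$.

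The map $\tilde u=\varepsilon^{-1/2}u$ thus has a bounded Hessian and satisfies $\det D^2\tilde u=\Delta F$. For $j\geqslant\sup\|D^2\tilde u\|$, its restriction to $4je_1+(-1,2)^2$ contradicts theorem \ref{model}.
\end{proof}

\begin{thebibliography}{McM98}

\bibitem[BK98]{BK} D. Burago and B. Kleiner. Separated nets in Euclidean space and Jacobians of biLipschitz maps. \emph{Geom. Funct. Anal.} 8 (1998), 273--282.

\bibitem[BN93]{BN} V. N. Berestovskij and I. G. Nikolaev. Multidimensional generalized Riemannian spaces. In \emph{Geometry IV}, Encyclopaedia Math. Sci. 70, Springer, 1993.

\bibitem[CFM05]{CFM} S. Conti, D. Faraco and F. Maggi. A new approach to counterexamples to $L^1$ estimates: Korn's inequality, geometric rigidity, and regularity for gradients of separately convex functions. \emph{Arch. Ration. Mech. Anal.} 175 (2005), 287--300.

\bibitem[Che26]{Ch} H. Cheng. Bounded curvature manifolds without Euclidean isometric immersions of bounded mean curvature. arXiv:2609.19168.

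\bibitem[DL16]{DL} C. De Lellis. The masterpieces of John Forbes Nash Jr. arXiv:1606.02551.

\bibitem[Gro17]{Gr} M. Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \emph{Bull. Amer. Math. Soc.} 54 (2017), 173--245.

\bibitem[Hei62]{He} E. Heinz. On Weyl's embedding problem. \emph{J. Math. Mech.} 11 (1962), 421--454.

\bibitem[Jac72]{Ja} H. Jacobowitz. Implicit function theorems and isometric embeddings. \emph{Ann. of Math.} 95 (1972), 191--225.

\bibitem[K\"al78]{Ka} A. K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \emph{Ark. Mat.} 16 (1978), 29--50.

\bibitem[KK16]{KK} B. Kirchheim and J. Kristensen. On rank one convex functions that are homogeneous of degree one. \emph{Arch. Ration. Mech. Anal.} 221 (2016), 527--558.

\bibitem[KL21]{KL} V. Kapovitch and A. Lytchak. Remarks on manifolds with two sided curvature bounds. arXiv:2101.03050.

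\bibitem[Lew22]{Le} M. Lewicka. The Monge--Amp\`ere system: convex integration in arbitrary dimension and codimension. arXiv:2210.04363.

\bibitem[LW26]{LW} Y. Luo and Q. Wang. A smooth metric without local $C^2$ isometric immersions in $\R^3$. arXiv:2612.41924.

\bibitem[LY06]{LY} A. Lytchak and A. Yaman. On H\"older continuous Riemannian and Finsler metrics. \emph{Trans. Amer. Math. Soc.} 358 (2006), 2917--2926.

\bibitem[McM98]{Mc} C. T. McMullen. Lipschitz maps and nets in Euclidean space. \emph{Geom. Funct. Anal.} 8 (1998), 304--314.

\bibitem[Mur78]{Mu} F. Murat. Compacit\'e par compensation. \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} (4) 5 (1978), 489--507.

\bibitem[Nas54]{Na1} J. Nash. $C^1$ isometric imbeddings. \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem[Nas56]{Na2} J. Nash. The imbedding problem for Riemannian manifolds. \emph{Ann. of Math.} 63 (1956), 20--63.

\bibitem[Nir53]{Ni} L. Nirenberg. The Weyl and Minkowski problems in differential geometry in the large. \emph{Comm. Pure Appl. Math.} 6 (1953), 337--394.

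\bibitem[Pog71]{Po} A. V. Pogorelov. An example of a two-dimensional Riemannian metric that does not admit a local realization in $E_3$. \emph{Dokl. Akad. Nauk SSSR} 198 (1971), 42--43.

\bibitem[Tak25]{Ta} J. Tak\'a\v{c}. Failure of Lang's Flat Chain Conjecture and non-regularity of the prescribed Jacobian equation. arXiv:2506.13718.

\end{thebibliography}

\end{document}
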